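\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\fX}{\mathfrak X}
\newcommand{\bbC}{\mathbb C}\newcommand{\bbR}{\mathbb R}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Hilb}{\mathsf{Hilb}}\newcommand{\op}{\mathrm{op}}\newcommand{\even}{\mathrm{ev}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Fer}{Fer}\DeclareMathOperator{\Rep}{Rep}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defnalpha}[thmalpha]{Definition}
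\newtheorem{facts}[thm]{Facts}
\newtheorem{construction}[thm]{Construction}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{The central charge is a Morita invariant of conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finite dimensional 3-Hilbert spaces describe unitary (2+1)D topological field theories with a topological boundary.
Chiral theories require an infinite dimensional counterpart, such as the 3-category of conformal nets.
We prove that this 3-category remembers the central charge as a real number, and not only modulo 24: two nets joined by a finite defect, and in particular two equivalent nets, have the same central charge.
We also prove that the free fermion has infinite order, which disproves the 576-periodicity conjecture of Douglas and Henriques.
Finally, a net with nonzero central charge is not isomorphic with bounded spread to the spin chain of any 3-Hilbert space, even with infinite dimensional sites.
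All three results follow from one theorem about conditional expectations on a local algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Higher Hilbert spaces are intended as the values of fully extended unitary topological field theories.
The notions of 2- and 3-Hilbert space are due to \cite{Bae97} and \cite{CFH26} respectively.
Ferrer, Hungar, Penneys, and Wesley developed the linear algebra of 3-Hilbert spaces in \cite{FHPW26}, and Wesley related them to the local data of (2+1)D unitary theories in \cite{Wes26}.
An orthonormal basis expresses a 3-Hilbert space as a sum of module 2-categories of unitary fusion categories.
The anyon theories which arise in this way are therefore Drinfeld centers, and chiral phases of matter are missing.

A chiral phase is expected to have a real invariant besides its anyons, namely the central charge $c$ of its edge \cite{Kit06}.
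The anyons determine $c$ only modulo 8.
One would like to know whether a higher category of operator algebras can hold all of $c$.
The natural candidate is the 3-category of conformal nets, defects, sectors, and intertwiners of Bartels, Douglas, and Henriques \cite{BDH15,BDH19,BDH18,BDH22}.
Equivalence in this 3-category categorifies Morita equivalence of von Neumann algebras.
Table \ref{table} compares it with $3\Hilb$.

\begin{table}[ht]
\begin{tabular}{|c||c|c|}
\hline
& $3\Hilb$ & conformal nets\\\hline\hline
1-morphisms & bimodule categories & defects\\\hline
anyons & Drinfeld center & $\Rep(\cA)$\\\hline
algebras on a line & fusion spin chain & $I\mapsto \cA(I)$\\\hline
expectation onto a half line & partial trace & only if $c=0$ (Thm.~\ref{thm:cut})\\\hline
invertible objects & $2\Hilb$, up to scale & contain a copy of $\bbZ$ (Thm.~\ref{thm:defect})\\\hline
\end{tabular}
\medskip
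\caption{\label{table}A finite and an infinite dimensional target for unitary (2+1)D theories}
\end{table}

It has been conjectured that this 3-category forgets part of $c$.
Let $\Fer(n)$ be the $\bbZ/2$-graded net of $n$ free fermions, which has $c=n/2$.
By analogy with Bott periodicity for Clifford algebras, Douglas and Henriques \cite{DH11} conjectured that the equivalence class of $\Fer(n)$ is periodic in $n$, with the period 576 of topological modular forms.
They established a lower bound of 24 for the period.
A defect need not be conformal and need not conserve energy, so the usual physical argument that an interface preserves $c$ does not apply to it.

In this article, we show that there is no period, and that the whole of $c$ is invariant.
By a \emph{net}, we mean a tensor product $\cN=\cA_+\otimes\cA_-^{\op}$ of a strongly additive positive energy conformal net with the opposite of another, and we set $c(\cN):=c(\cA_+)-c(\cA_-)$; see \S\ref{sec:nets}.
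The following notion imitates the partial trace over the left half of a spin chain.

\begin{defnalpha}\label{defn:cut}
A \emph{cut} of a net $\cN$ consists of points $s<a<b<t$ and a faithful normal conditional expectation $E\colon \cN[s,t]\to R$ onto a von Neumann subalgebra with finite dimensional center such that
\[
\cN[b,t]\subseteq R\subseteq \cN[a,t].
\]
\end{defnalpha}

\begin{thmalpha}\label{thm:cut}
If a net $\cN$ admits a cut, then $c(\cN)=0$.
\end{thmalpha}

No rationality is assumed here.
We prove Theorem \ref{thm:cut} in \S\ref{sec:toolbox} by comparing two computations of a momentum.
A cut and its mirror images divide a circle into $N$ cells.
From them we build commuting local projections whose joint range is spanned by one vector $\Xi_N$.
For odd $N$, this vector is positive in the standard form of a half circle.
It therefore overlaps the vacuum, and so it has zero momentum.
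Moreover, $\Xi_{N+2}$ is obtained from $\Xi_N$ by a local operator which does not depend on $N$.
On the other hand, the momentum operators of the two circles differ by a fixed local term and by a Casimir term of order $c/N^2$.
These facts are compatible for all $N$ only if $c=0$.

In \S\ref{sec:applications}, we extract cuts from defects and obtain the following two results.

\begin{thmalpha}[Morita invariance]\label{thm:defect}
If there is a nonzero finite defect between two nets $\cA$ and $\cB$, then $c(\cA)=c(\cB)$.
In particular, finite index nets which are equivalent in the 3-category of conformal nets have the same central charge.
\end{thmalpha}

\begin{thmalpha}[No periodicity]\label{thm:fermion}
For every $n\geq1$, the graded net $\Fer(n)$ is not equivalent to the trivial net.
\end{thmalpha}

Our last result compares nets with 3-Hilbert spaces directly.
A composable sequence of 1-morphisms $X_k$ in a 3-Hilbert space determines a \emph{fusion spin chain}, with local algebras $\End(X_k\otimes\cdots\otimes X_l)$.
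Such chains are the boundary algebras of string-net models \cite{JNPW25}.
We also allow an arbitrary separable Hilbert space at each site; see Definition \ref{defn:chain}.

\begin{thmalpha}[No lattice model]\label{thm:chain}
Let $\cN$ be a net, restricted to the line.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $\cN$ is isomorphic with bounded spread to a fusion spin chain, then $c(\cN)=0$.
\item If $\cN$ is isomorphic with bounded spread to a finite index net $\cB$, then $c(\cN)=c(\cB)$.
\end{enumerate}
\end{thmalpha}

\begin{rem}
The closest earlier work known to us is by Sopenko, on invertible states of 2D spin systems.
In \cite{Sop24}, he uses permutations of copies of a state to define an index which conjecturally measures $c$ modulo 24.
In \cite{Sop25}, he refines this index using reflection positivity, and conjectures that the refinement measures $c$ itself.
The idea that reflection positivity normalizes the action of a finite rotation group, and thereby detects more than $c$ modulo 24, is his.
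Reading off $c$ from the Casimir momentum is the momentum polarization method of \cite{TZQ13}.
The two projections in Construction \ref{cstr:ep} are modeled on the unit and counit for the adjoint of a defect in \cite{BDH22}.
\end{rem}

\begin{rem}
Hellerman, Orlando, and Watanabe \cite{HOW21} argued on physical grounds that a theory with a gravitational anomaly has no local tensor factorization.
Theorems \ref{thm:cut} and \ref{thm:chain} are rigorous statements of this kind.
Kapustin and Spodyneiko \cite{KS19} derived a related obstruction from energy currents, which requires a local lattice Hamiltonian.
For abstract spin chains with finite dimensional local algebras, \cite{HJJY25} gives conditions under which the DHR category is a Drinfeld center.
Theorem \ref{thm:chain} applies even when the representation category gives no obstruction.
\end{rem}

\medskip\noindent
\textbf{Applications.}
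Holomorphic nets are invertible objects \cite{BDH22}, and their representation categories are trivial.
By Theorem \ref{thm:defect}, every nontrivial holomorphic net has infinite order.
For instance, the moonshine net and the cube of the $E_8$ net are not equivalent to the trivial net, although both have $c=24$.
By Theorem \ref{thm:chain}, neither can be regularized as a spin chain with bounded spread, whatever the dimension of the sites.

\medskip\noindent
\textbf{Towards a classification.}
We do not prove a converse.
It is natural to ask whether two finite index nets are equivalent as soon as they have the same central charge and braided equivalent representation categories.
A positive answer would identify the equivalence classes of such nets with pairs of the kind expected to classify (2+1)D topological phases.

\section{Background on conformal nets}

In this section, we collect the facts about nets and standard forms that we use, and we prove two preliminary lemmas.

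\begin{nota}
Hilbert spaces are separable, and an \emph{expectation} is a faithful normal conditional expectation.
We write $\tau_s(x):=x+s$ and $j_s(x):=2s-x$ for the translations and reflections of $\bbR$, and $\cN[s,t]$ for $\cN([s,t])$.
\end{nota}

\subsection{Nets and their doubles}\label{sec:nets}

\begin{defn}
A \emph{chiral net} $\cA$ is an irreducible, local, diffeomorphism covariant, positive energy conformal net on $S^1$ which is strongly additive.
The split property is then automatic \cite{MTW18}.
By \cite[\S4]{BDH15}, $\cA$ extends to a functor on all oriented intervals.
The \emph{opposite} $\cA^{\op}(I):=\cA(\overline I)$ is the complex conjugate net, acting on the conjugate Hilbert space.

A \emph{net} is a tensor product $\cN=\cA_+\otimes\cA_-^{\op}$ with $\cA_\pm$ chiral, and $c(\cN):=c(\cA_+)-c(\cA_-)$.
Nets are closed under tensor products and opposites.
We say that $\cN$ has \emph{finite index} if $\cA_\pm$ have finite two-interval index \cite{KLM01}.
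\end{defn}

The trivial net $\bbC$ has $c=0$, so we may assume that $\cN\neq\bbC$.
Let $H$ be the vacuum Hilbert space and $\Omega$ the vacuum vector.

\begin{facts}[{\cite{BGL93,GF93}, \cite[\S4]{BDH15}}]\mbox{}
\begin{enumerate}[label=(N\arabic*)]
\item\label{N:local}
Each $\cN(I)$ is a type $\mathrm{III}$ factor.
Intervals with disjoint interiors have commuting algebras, and $\cN[r,t]=\cN[r,s]\vee\cN[s,t]$ for $r<s<t$.
\item
A diffeomorphism $\gamma\colon I\to I'$ induces an isomorphism $\gamma\colon\cN(I)\to\cN(I')$, which is antilinear if $\gamma$ reverses orientation.
This is functorial and compatible with inclusions.
\item\label{N:circle}
For $\Lambda>0$, the identification $\bbR/\Lambda\bbZ\cong S^1$ gives faithful normal representations $\pi_\Lambda$ on $H$ of the algebras $\cN(I)$ with $|I|<\Lambda$.
The algebras of complementary arcs are each other's commutants (Haag duality).
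Each orientation preserving diffeomorphism $\bbR/\Lambda\bbZ\to\bbR/\Lambda'\bbZ$ is implemented by a unitary on $H$, unique up to a phase.
For rotations, this unitary can be chosen to fix $\Omega$.
\item\label{N:double}
If $\Lambda=2(t-s)$, then $\Omega$ is cyclic and separating for $\pi_\Lambda(\cN[s,t])$, and its modular conjugation $J$ implements the reflection of $\bbR/\Lambda\bbZ$ fixing $s$ and $t$.
Thus $H$ is the standard form $L^2\cN[s,t]$, and $\Omega$ lies in the positive cone.
We call this circle the \emph{double} of $[s,t]$.
\end{enumerate}
\end{facts}

We usually suppress $\pi_\Lambda$.
By faithfulness, an identity between elements of $\cN(I)$ can be checked on any circle longer than $I$, and it then holds on every such circle.
By \ref{N:local} and Haag duality, for $r<s<t$ we have
\begin{equation}\label{eq:duality}
\cN[s,t]'\cap\cN[r,t]=\cN[r,s]
\qquad\text{and}\qquad
\cN[r,s]'\cap\cN[r,t]=\cN[s,t].
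\end{equation}

\begin{rem}\label{rem:natural}
Let $\gamma\colon[s,t]\to[s',t']$ be a diffeomorphism which is a translation near each endpoint.
It extends by reflection to a diffeomorphism between the doubles.
The canonical unitary $L^2\cN[s,t]\to L^2\cN[s',t']$ induced by $\gamma$ commutes with $J$, so it implements this extension on both half circles.
The two halves act irreducibly together, so this unitary agrees up to a phase with the one from \ref{N:circle}.
\end{rem}

\subsection{Standard forms and expectations}

\begin{facts}[{\cite{Haa75,Tak72,CD75}}]
Let $M$ be a von Neumann algebra with standard form $L^2M$.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S:Jones}
An expectation $E\colon M\to R$ gives an inclusion of $R$--$R$ bimodules $L^2R\subseteq L^2M$ which preserves $J$ and the positive cones.
The \emph{Jones projection} $e$ onto $L^2R$ satisfies $exe=E(x)e$ and $R=M\cap\{e\}'$, and $x\mapsto xe$ is injective on $R$.
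\item\label{S:corner}
For a projection $q\in M$, the subspace $qJqJ\,L^2M$ is the standard form of $qMq$, and its positive cone lies in that of $M$.
\item\label{S:overlap}
A nonzero positive vector is not orthogonal to any cyclic and separating positive vector.
\item\label{S:unique}
Two expectations $M\to R$ which agree on $R'\cap M$ are equal.
\end{enumerate}
\end{facts}

\begin{lem}\label{lem:minimal}
Let $E\colon M\to R$ be an expectation onto a factor, and let $\psi$ be a faithful normal state on $R$.
Set $L:=R'\cap M$ and $F:=R\vee JRJ$.
There is a minimal projection $p\in F$ with $JpJ=p$ such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $L$ and $JLJ$ are each other's commutants on $pL^2M$, and
\item in any normal representation of $F$ which is $L^2R$ as an $R$--$R$ bimodule, $p$ is the projection onto the positive vector $\psi^{1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
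The modular group of $\varphi:=\psi\circ E$ preserves $R$, and hence $L$.
By Takesaki's theorem, there is a $\varphi$-preserving expectation $E_0\colon M\to L\vee R$.
Since $E(L)\subseteq Z(R)=\bbC$, the state $\varphi$ is a product state on $L\vee R$.
Thus $L^2(L\vee R)=L^2L\otimes L^2R$ inside $L^2M$.

We claim that every $R$--$R$ bimodule map $T\colon L^2R\to L^2M$ has range in this subspace.
Let $\iota\colon L^2R\to L^2M$ be the inclusion, and set $S:=T+\lambda\iota$ for $\lambda\in\bbC$.
Then $y\mapsto S^*yS$ is a normal completely positive $R$--$R$ bimodule map $M\to R$, and $S^*S$ is a scalar.
Hence $E+S^*(\,\cdot\,)S$ is a multiple of an expectation onto $R$.
By \ref{S:unique}, every expectation $E_1\colon M\to R$ satisfies $E_1=E_1\circ E_0$.
So $S^*yS=0$ for all $y\in\ker E_0$, and varying $\lambda$ gives $\iota^*yT=0$.
The vectors $y^*\varphi^{1/2}$ with $y\in\ker E_0$ are dense in the orthogonal complement of $L^2(L\vee R)$, which proves the claim.

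As $R$ is a factor, $L^2R$ is an irreducible $F$-module.
By the claim, its isotypic component in $L^2M$ is $L^2L\otimes L^2R$.
The projection $z$ onto this component is central in $F$, and $Fz=1\otimes B(L^2R)$.
Let $p\in Fz$ be the projection onto $L^2L\otimes\psi^{1/2}$.
It is minimal, it commutes with $J$, and it satisfies (1).
For (2), a normal representation of $F$ is determined by its restrictions to $R$ and $JRJ$.
\end{proof}

\subsection{The Casimir phase}

Let $U_\Lambda$ be the unitary which implements $\tau_2$ on $\bbR/\Lambda\bbZ$ and fixes $\Omega$.
Let $\sigma$ be a diffeomorphism of $\bbR$ which is the identity near $(-\infty,0]$ and equals $\tau_4$ near $[2,\infty)$.
For $\Lambda\geq2$, its restriction to $[0,\Lambda]$ induces a diffeomorphism $\bbR/\Lambda\bbZ\to\bbR/(\Lambda+4)\bbZ$.
Let $V_\Lambda$ be a unitary implementing it.
The next lemma is the only place where the central charge enters.

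\begin{lem}\label{lem:Casimir}
There is a unitary $y_0\in\cN[-2,2]$ such that for all $\Lambda>4$,
\[
V_\Lambda^*\,U_{\Lambda+4}\,V_\Lambda
=\exp\left(-\frac{2\pi i\,c(\cN)}{3\Lambda(\Lambda+4)}\right)U_\Lambda\,\pi_\Lambda(y_0).
\]
\end{lem}
\begin{proof}
The statement is stable under tensor products and complex conjugation, so we may assume that $\cN$ is chiral, with central charge $c$.

We use the following properties of the stress tensor \cite{FH05,CW05}.
For a smooth real vector field $f\partial_\theta$ on $S^1$, the operator $T(f)$ is essentially self-adjoint on the finite energy vectors, and it is linear in $f$ there.
It generates the flow of $f\partial_\theta$, it is affiliated with the algebra of any interval containing the support of $f$, and $T(1)=L_0$.
The shifted operator $\widehat T(f):=T(f)-\frac{c}{48\pi}\int f\,d\theta$ transforms under a diffeomorphism $\gamma$ by
\begin{equation}\label{eq:Schwarzian}
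U(\gamma)\widehat T(f)U(\gamma)^*=\widehat T(\gamma_*f)-\frac{c}{24\pi}\int\{\gamma,\theta\}f\,d\theta,
\end{equation}
where $\{\gamma,\theta\}$ is the Schwarzian derivative in the angular coordinate.
The last term is unchanged by rescaling the coordinate on the source or on the target.
Hence \eqref{eq:Schwarzian} also holds for the corresponding operators $\widehat T_\Lambda(f)$ on the circles $\bbR/\Lambda\bbZ$, written in the coordinate $x$.

Set $f:=1/\sigma'-1$, which is supported in $[0,2]$.
Applying \eqref{eq:Schwarzian} to a diffeomorphism between two circles which is the identity near $[0,2]$, we see that
\[
e^{is\widehat T_\Lambda(f)}=\pi_\Lambda(u_s)
\]
for unitaries $u_s\in\cN[0,2]$ which do not depend on $\Lambda$.
Next, let
\[
P_\Lambda:=\widehat T_\Lambda(1)=\frac{2\pi}{\Lambda}\left(L_0-\frac{c}{24}\right).
\]
Since $\sigma^{-1}_*\partial_x=(1+f)\partial_x$, equation \eqref{eq:Schwarzian} gives
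$V_\Lambda^*P_{\Lambda+4}V_\Lambda=\widehat T_\Lambda(1+f)+\kappa$.
The constant $\kappa$ is an integral over the set where $\sigma$ is not a translation, so it does not depend on $\Lambda$.
By the Trotter product formula,
\begin{align*}
e^{-2iP_\Lambda}e^{2i\widehat T_\Lambda(1+f)}
&=\lim_{k\to\infty}e^{-2iP_\Lambda}\left(e^{2iP_\Lambda/k}\,\pi_\Lambda(u_{2/k})\right)^k\\
&=\lim_{k\to\infty}\pi_\Lambda\left(\tau_{-2(k-1)/k}(u_{2/k})\cdots\tau_{-2/k}(u_{2/k})\,u_{2/k}\right)
\end{align*}
in the strong topology.
The products in the last line are unitaries in $\cN[-2,2]$ which do not depend on $\Lambda$.
As $\pi_\Lambda$ is faithful and normal, they converge in $\cN[-2,2]$.
Let $y_0$ be $e^{2i\kappa}$ times their limit.
Then $V_\Lambda^*e^{2iP_{\Lambda+4}}V_\Lambda=e^{2iP_\Lambda}\pi_\Lambda(y_0)$.
The result follows on substituting $e^{2iP_\Lambda}=e^{-\pi ic/(6\Lambda)}U_\Lambda$.
\end{proof}

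\section{The toolbox for cuts}\label{sec:toolbox}

Throughout this section, $\cN$ is a net with a cut $E\colon M\to R$.
After applying a diffeomorphism, we may assume that $M=\cN[0,1]$ and $0<a<b<1$.

\begin{rem}\label{rem:factor}
We may also assume that $R$ is a factor.
Indeed, let $z$ be a minimal projection in the center of $R$.
By \eqref{eq:duality}, $z$ lies in the type $\mathrm{III}$ factor $\cN[a,b]$, so $z=vv^*$ for an isometry $v\in\cN[a,b]$.
Then $x\mapsto v^*E(vxv^*)v$ is an expectation of $M$ onto the factor $v^*Rv$.
This factor contains $\cN[b,1]$ and is contained in $\cN[a,1]$.
\end{rem}

\subsection{Two local projections}

\begin{construction}\label{cstr:ep}
We work on the double of $[0,1]$, where $H=L^2M$.
The Jones projection $e$ of $E$ commutes with $R$ and $JRJ$, and hence with $\cN[b,1]\vee\cN[1,2-b]=\cN[b,2-b]$.
By Haag duality,
\[
e\in\cN[-b,b],\qquad j_0(e)=e.
\]
The \emph{cell algebra} $F:=R\vee j_1(R)\subseteq\cN[a,2-a]$ acts on $H$ as $R\vee JRJ$.
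Fix a faithful normal state $\psi$ on $R$.
Lemma \ref{lem:minimal} gives a minimal projection
\[
p\in F,\qquad j_1(p)=p.
\]
We now regard $e$ and $p$ as local operators on the line, and we set
\[
e_k:=\tau_{2k}(e),\qquad p_k:=\tau_{2k}(p),\qquad F_k:=\tau_{2k}(F)\qquad\qquad(k\in\bbZ).
\]
\end{construction}

One should think of $e_k$ as severing the line at the point $2k$, and of $p_k$ as placing the cell $[2k,2k+2]$ in a pure state.
Note that $j_1(e_0)=e_1$, and that $j_0(e_k)=e_{-k}$ and $j_0(p_k)=p_{-k-1}$.

The projection $e_0$ commutes with $R$, and it commutes with $j_1(R)\subseteq\cN[1,2]$ by locality.
So $e_0$ commutes with $F_0$, and by reflection so does $e_1$.
By locality, it follows that each $F_k$ commutes with every $e_l$ and with every $F_l$ for $l\neq k$.
In particular, all the projections $e_k$ and $p_k$ commute.

For $t>b$, we define
\[
R_t:=\cN[0,t]\cap\{e\}'.
\]
Thus $R_1=R$ by \ref{S:Jones}.

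\begin{lem}\label{lem:extend}
Let $b<s<t$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $R_t$ is a factor with $\cN[b,t]\subseteq R_t\subseteq\cN[a,t]$.
There is an expectation $E_t\colon\cN[0,t]\to R_t$ whose Jones projection on the double of $[0,t]$ is $e$.
\item $E_t$ restricts to $E_s$, and $R_t=R_s\vee\cN[s,t]$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a diffeomorphism $\gamma\colon[0,1]\to[0,t]$ which is the identity near $[0,b]$ and a translation near $1$.
Its extension to the doubles fixes $e$.
So $R_t=\gamma(R)$, and (1) holds with $E_t:=\gamma E\gamma^{-1}$ by Remark \ref{rem:natural}.

For $x\in\cN[0,s]$, we have $E_t(x)e=exe=E_s(x)e$, so $E_t(x)=E_s(x)$ by \ref{S:Jones}.
By \ref{N:local}, the products $xy$ with $x\in\cN[0,s]$ and $y\in\cN[s,t]$ span a $\sigma$-weakly dense subspace of $\cN[0,t]$.
Since $E_t(xy)=E_s(x)y$, we obtain (2).
\end{proof}

\begin{nota}
We write $R^k_t:=\tau_{2k}(R_{t-2k})$ for $t>2k+b$.
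For $t<2-b$, we write $\overline R_t:=j_1(R_{2-t})=\cN[t,2]\cap\{e_1\}'$.
By Lemma \ref{lem:extend}(2) and its mirror image,
\begin{equation}\label{eq:cell}
F=R_s\vee\overline R_s\qquad\qquad\forall\,s\in(b,2-b).
\end{equation}
\end{nota}

\subsection{The zigzag relation}

The next lemma says that freezing the first cell of a severed half line leaves the same severed half line, one cell shorter.

\begin{lem}\label{lem:zigzag}
For $t>2+b$, we have $p_0e_1\,R^0_t\,p_0e_1\subseteq R^1_t\,p_0e_1$.
\end{lem}
\begin{proof}
After applying a diffeomorphism which is the identity near $(-\infty,2+b]$, we may assume that $t=4$.
Set
\[
Y:=\overline R_1'\cap\cN[1,4],\qquad\text{so that}\qquad j_1(Y)=R'\cap\cN[-2,1].
\]
Both algebras commute with $F$.

\smallskip\noindent\underline{Step 1:} $p\,R_4\,p\subseteq Yp$.

Choose a diffeomorphism $\bbR/2\bbZ\to\bbR/6\bbZ$ which commutes with $j_1$, is the identity on $[a,2-a]$, and maps $[0,1]$ onto $[-2,1]$.
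It fixes $F$ pointwise, and it carries $L=R'\cap M$ to $j_1(Y)$ and $j_1(L)$ to $Y$.
By Lemma \ref{lem:minimal}(1), on the circle $\bbR/6\bbZ$ the algebras $Y$ and $j_1(Y)$ are each other's commutants on $pH$.
On this circle, $j_1(Y)$ commutes with $R$ and with $\cN[1,4]$, and hence with $R_4=R\vee\cN[1,4]$.
So for $x\in R_4$, there is a $y\in Y$ with $pxp=yp$.
This is an identity in $\cN[0,4]$, so it holds on the line.

\smallskip\noindent\underline{Step 2:} $e_1Ye_1\subseteq R^1_4\,e_1$.

We work on the double of $[2,4]$, which is $\bbR/4\bbZ$.
By Lemma \ref{lem:extend}(1), $e_1H$ is the standard form of $R_4^1$.
The commutant of $R_4^1$ on this subspace is given by
\[
j_2(R^1_4)=\overline R_0=\overline R_1\vee\cN[0,1].
\]
This algebra commutes with $e_1$.
It also commutes with $Y$, since $[0,1]$ and $[1,4]$ are complementary arcs.
So for $y\in Y$, there is an $r\in R^1_4$ with $e_1ye_1=re_1$.
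This is an identity in $\cN[1,4]$, so it holds on the line.

\smallskip
Combining the two steps, $p_0e_1\,x\,p_0e_1=e_1ye_1\,p_0=r\,p_0e_1$.
\end{proof}

Set $q_0:=1$ and $q_{m+1}:=q_m\,p_m\,e_{m+1}$, so that $q_m=p_0e_1p_1e_2\cdots p_{m-1}e_m$.

\begin{cor}\label{cor:zigzag}
For $m\geq0$ and $t>2m+b$, the projection $q_m$ is a nonzero element of $R_t$ which commutes with $R^m_t$, and
\[
q_m\,R_t\,q_m=R^m_t\,q_m.
\]
\end{cor}
\begin{proof}
Let $m\geq1$, as the case $m=0$ is trivial.
We have $p_0\in R\vee\cN[1,2]\subseteq R_t$, and the other factors of $q_m$ lie in $\cN[b,t]\subseteq R_t$.
The factor $e_m$ commutes with $R^m_t$ by definition, and the others commute with it by locality.
The inclusion $\subseteq$ follows by induction from the translates of Lemma \ref{lem:zigzag}.
The inclusion $\supseteq$ holds because $R^m_t\subseteq R_t$.

It remains to show that $q_m\neq0$ implies $q_{m+1}\neq0$.
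Since $q_m$ commutes with the factor $R^m_{2m+2}$, which contains $p_m$, we have $q_mp_m\neq0$.
This projection lies in $\cN[0,2m+2]\cap\{e_{m+1}\}'$.
Multiplication by $e_{m+1}$ is injective on that algebra, by \ref{S:Jones} and the mirror image of Lemma \ref{lem:extend}(1).
\end{proof}

\subsection{A vector with zero momentum}

On the circle $\bbR/2N\bbZ$, the projections $e_k$ and $p_k$ depend only on $k\in\bbZ/N$, and they commute.
For $N=1$, this holds because $e$ commutes with $R\vee JRJ$.
For $N\geq3$, any two of them either have disjoint supports or lie in a common arc.
For odd $N$, let $\Pi_N$ be the product of these $2N$ projections.

\begin{prop}\label{prop:Xi}
For odd $N$, the projection $\Pi_N$ has rank one.
A unit vector $\Xi_N$ in its range has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $U_{2N}\,\Xi_N=\Xi_N$.
\item For each $y\in\cN[-2,2]$, the number $\langle\Xi_N|\,y\,\Xi_N\rangle$ is the same for all odd $N\geq5$.
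\end{enumerate}
\end{prop}
\begin{proof}
Write $N=2m+1$, and view the circle as the double of $[0,N]$.
Its modular conjugation $J$ implements $j_0$, so
\[
\Pi_N=p_m\cdot q_mJq_mJ\cdot e_0.
\]
We apply these factors from right to left.
By Lemma \ref{lem:extend}(1), $e_0H=L^2R_N$.
By \ref{S:corner} and Corollary \ref{cor:zigzag}, the projection $q_mJq_mJ$ cuts this down to the standard form of $R^m_Nq_m$.
Since $R^m_N$ is a factor and $q_m\neq0$, this subspace is $L^2R^m_N$ as a bimodule over $R^m_N=\tau_{2m}(R)$.
It carries a normal representation of $F_m=R^m_N\vee JR^m_NJ$.
By Lemma \ref{lem:minimal}(2), $p_m$ acts on it as the projection onto a single positive vector.

Thus $\Pi_N$ has rank one.
Each of the inclusions above preserves positive cones, so the range of $\Pi_N$ contains a nonzero vector in the positive cone of $\cN[0,N]$.
By \ref{N:double} and \ref{S:overlap},
\begin{equation}\label{eq:overlap}
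\langle\Omega|\Xi_N\rangle\neq0.
\end{equation}
The rotation $U_{2N}$ permutes the factors of $\Pi_N$, so $\Xi_N$ is an eigenvector of it.
As $U_{2N}\Omega=\Omega$, the eigenvalue is $1$ by \eqref{eq:overlap}.
This proves (1).

By (1), we may replace $y$ in (2) by $y':=\tau_4(y)\in\cN[2,6]\subseteq R_7$.
Corollary \ref{cor:zigzag} gives $q_3y'q_3=xq_3$ for some $x\in R^3_7\subseteq F_3$.
Since $p_3$ is minimal in $F_3$, there is a scalar $\lambda$ with
\[
q_3p_3\,y'\,q_3p_3=\lambda\,q_3p_3.
\]
This identity holds in $\cN[0,8]$, and hence on every circle with $N\geq5$.
On such a circle $q_3p_3\Xi_N=\Xi_N$, so $\langle\Xi_N|\,y'\,\Xi_N\rangle=\lambda$.
\end{proof}

\subsection{Inserting two cells}

We now choose the diffeomorphism $\sigma$ of Lemma \ref{lem:Casimir} to be the identity near $(-\infty,b]$ and to equal $\tau_4$ near $[2-b,\infty)$.
It stretches one cell over three.

\begin{lem}\label{lem:insert}
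There is a $w\in F$ such that for every odd $N\geq3$, the vector $V_{2N}\,w\,\Xi_N$ equals $\Xi_{N+2}$ up to a phase.
\end{lem}
\begin{proof}
The projection $q_2p_2=p_0e_1p_1e_2p_2$ lies in $R_5\vee\tau_4(\overline R_1)$.
Let $s:=\sigma^{-1}(5)$, which lies in $(b,2-b)$.
Since $\sigma(e_0)=e_0$ and $\sigma(e_1)=e_3$, we have $\sigma^{-1}(R_5)=R_s$ and $\sigma^{-1}(\tau_4(\overline R_1))=\overline R_s$.
So by \eqref{eq:cell},
\[
q:=\sigma^{-1}(q_2p_2)\in F.
\]
The diffeomorphism of circles induced by $\sigma$ fixes $e_0$.
For $1\leq k\leq N-1$, it sends $e_k$ to $e_{k+2}$ and $p_k$ to $p_{k+2}$.
Therefore, for every odd $N$,
\begin{equation}\label{eq:pullback}
V_{2N}^*\,\Pi_{N+2}\,V_{2N}=q\,\prod_{k\in\bbZ/N}e_k\prod_{0\neq k\in\bbZ/N}p_k.
\end{equation}

Taking $N=1$ shows that $qe_0\neq0$ on the double of $[0,1]$.
There $e_0H=L^2R$ is an irreducible $F$-module, and both $q$ and $p$ are nonzero on it.
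Hence $qFp\neq0$.
As $p$ is minimal, we can choose $w\in qFp$ with $w^*w=p$.

For $N\geq3$, the operator $w$ commutes with every factor on the right of \eqref{eq:pullback} except possibly $q$, and $qw=w$.
So $w\Xi_N$ is a unit vector in the range of the rank one projection \eqref{eq:pullback}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
Let $y_0$ and $w$ be as in Lemmas \ref{lem:Casimir} and \ref{lem:insert}, and set
\[
y:=\tau_{-2}(w^*)\,y_0\,w\in\cN[-2,2].
\]
Let $N\geq5$ be odd, and write $\theta_N:=\dfrac{\pi\,c(\cN)}{6N(N+2)}$.
Using Proposition \ref{prop:Xi}(1) on both circles, and Lemma \ref{lem:Casimir} with $\Lambda=2N$, we calculate
\begin{align*}
1&=\langle\Xi_{N+2}|\,U_{2N+4}\,\Xi_{N+2}\rangle\\
&=\langle w\Xi_N|\,V_{2N}^*U_{2N+4}V_{2N}\,w\Xi_N\rangle\\
&=e^{-i\theta_N}\langle\Xi_N|\,w^*\,U_{2N}\,y_0\,w\,\Xi_N\rangle\\
&=e^{-i\theta_N}\langle\Xi_N|\,y\,\Xi_N\rangle.
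\end{align*}
By Proposition \ref{prop:Xi}(2), $e^{i\theta_N}$ does not depend on $N$.
Since $\theta_N\to0$, it follows that $\theta_N\in2\pi\bbZ$ for all odd $N\geq5$, and then that $\theta_N=0$ for large $N$.
Hence $c(\cN)=0$.
\end{proof}

\section{The central charge is invariant}\label{sec:applications}

We now produce cuts in three situations.

\subsection{Finite defects}\label{sec:defects}

An $\cA$--$\cB$ \emph{defect} $D$ assigns von Neumann algebras to bicolored intervals, and it agrees with $\cA$ on white intervals and with $\cB$ on black ones \cite{BDH19}.
Consider a circle whose left half is white and whose right half is black.
The \emph{vacuum sector} $H_D$ carries compatible normal actions of the algebras of its arcs, and arcs with disjoint interiors act by commuting operators.
Divide the circle into a white arc $I_l$, a black arc $I_r$, and two arcs $I_\top$ and $I_\bot$ around the points where the color changes.
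By the split property, $\cA(I_l)\vee\cB(I_r)$ is a spatial tensor product.

\begin{defn}[\cite{BDH22}]
The defect $D$ is \emph{finite} if $D(I_\top)\vee D(I_\bot)$ is also a spatial tensor product and the inclusion
\[
D(I_\top)\mathbin{\overline\otimes}D(I_\bot)\subseteq\big(\cA(I_l)\mathbin{\overline\otimes}\cB(I_r)\big)'
\]
has finite index.
This does not depend on the choice of arcs, since diffeomorphisms supported in one color are inner.
\end{defn}

It is proved in \cite{BDH22} that a dualizable defect between finite index nets is finite.
In particular, this holds for an invertible defect.

\begin{prop}\label{prop:defectcut}
If there is a nonzero finite $\cA$--$\cB$ defect, then $\cN:=\cA\otimes\cB^{\op}$ admits a cut.
\end{prop}
\begin{proof}
Choose $I_l$ and $I_r$ to be mirror images in the vertical axis.
Enlarge them symmetrically at both ends, to a white arc $I_l^+$ and a black arc $I_r^+$.
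Projection to the vertical axis identifies the two pairs with intervals $K\subset K^+$.
It preserves the orientation of one arc and reverses that of the other.
Thus
\[
\cA(I_l^+)\mathbin{\overline\otimes}\cB(I_r^+)=\cN(K^+),
\]
compatibly with subintervals.

Embed $K^+$ as an arc in a circle.
Both $H_D$ and the vacuum Hilbert space $H$ of $\cN$ are nonzero separable normal representations of the type $\mathrm{III}$ factor $\cN(K^+)$.
We may therefore identify them.
By Haag duality, $\cN(K)'$ is then the algebra of the complementary arc of $K$, which we parametrize as $[0,1]$.

The two components of $K^+\setminus K$ are end segments $[0,a]$ and $[b,1]$ of this arc.
Let $L$ and $R$ be the algebras $D(I_\top)$ and $D(I_\bot)$, named so that $\cN[0,a]\subseteq L$ and $\cN[b,1]\subseteq R$.
By hypothesis, $L\mathbin{\overline\otimes}R$ has finite index in the factor $\cN[0,1]$.
So it has finite dimensional center, and it is the range of an expectation.
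Composing with the slice map of a faithful normal state on $L$ gives an expectation $\cN[0,1]\to R$.
Finally, $R$ commutes with $\cN[0,a]$, so $R\subseteq\cN[a,1]$ by \eqref{eq:duality}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:defect}]
By Proposition \ref{prop:defectcut} and Theorem \ref{thm:cut}, we have $c(\cA)-c(\cB)=c(\cA\otimes\cB^{\op})=0$.
\end{proof}

\begin{ex}\label{ex:identity}
For the identity defect of a net $\cB$, the inclusion above is the two-interval inclusion of \cite{KLM01}.
So $\cB\otimes\cB^{\op}$ admits a cut whenever $\cB$ has finite index.
\end{ex}

\subsection{Application: the free fermion has infinite order}

Fix $n\geq1$.
The local algebras of $\Fer(n)$ are $\bbZ/2$-graded type $\mathrm{III}$ factors containing odd unitaries.
On the Fock space, the algebras of complementary arcs are each other's graded commutants.
The even part $\cE:=\Fer(n)^{\even}$ is a chiral net with $c(\cE)=n/2$; see \cite{Boc96}, and \cite{Xu05} for strong additivity.

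We use only the following part of the notion of equivalence for graded nets in \cite{DH11}.
An equivalence between $\Fer(n)$ and $\bbC$ includes a $\Fer(n)$--$\bbC$ defect $D$, a $\bbC$--$\Fer(n)$ defect $D'$, and an invertible sector between the identity defect of $\Fer(n)$ and the composite of $D$ and $D'$.
Composition over the trivial net is the graded tensor product $\widehat\otimes$.
Let $S_\top$ and $S_\bot$ be the upper and lower halves of the circle, and let $I$ be an arc containing $S_\top$ in its interior.
The sector is then a nonzero graded Hilbert space $K$ with the following structure.
\begin{itemize}
\item The algebra $\Fer(n)(I)$ acts normally on $K$, respecting the gradings.
\item The graded commutant of $\Fer(n)(S_\top)$ on $K$ is $L\mathbin{\widehat\otimes}Q$, where $L$ and $Q$ are the values of $D$ and $D'$ on the two halves of $S_\bot$.
\item The algebras of the two components of $I\setminus S_\top$ are contained in $L$ and in $Q$ respectively.
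\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:fermion}]
Suppose such a $K$ exists.
The grading of $\Fer(n)(I)$ is outer, since a unitary implementing it would be central in the factor $\cE(I)$.
So the crossed product $\Fer(n)(I)\rtimes\bbZ/2$ is a type $\mathrm{III}$ factor.
We may therefore identify $K$ with the Fock space as a graded $\Fer(n)(I)$-module.
Parametrizing $S_\bot$ as $[0,1]$, and interchanging $L$ and $Q$ if necessary, we obtain $0<a<b<1$ with
\[
\Fer(n)[0,1]=L\mathbin{\widehat\otimes}Q,\qquad \Fer(n)[0,a]\subseteq L,\qquad\Fer(n)[b,1]\subseteq Q.
\]

Slicing with an even faithful normal state on $L$ gives a grading preserving expectation onto $Q$.
It restricts to an expectation $\cE[0,1]\to R:=Q^{\even}$.
The algebra $R$ contains $\cE[b,1]$ and commutes with $\cE[0,a]$, so $R\subseteq\cE[a,1]$ by \eqref{eq:duality}.

Let $z$ be central in $R$.
By \eqref{eq:duality}, $z\in\cE[a,b]$, so $z$ commutes with an odd unitary in $\Fer(n)[b,1]$.
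This unitary generates $Q$ together with $R$, so $z$ commutes with $Q$.
Being an even element of $Q$, it also commutes with $L$, and so it is a scalar.

Thus $\cE$ admits a cut.
Since $c(\cE)=n/2\neq0$, this contradicts Theorem \ref{thm:cut}.
\end{proof}

\begin{rem}
Since $\Fer(1)$ is invertible \cite{DH11} and $\Fer(n)=\Fer(1)^{\otimes n}$, it follows that $\Fer(m)$ and $\Fer(n)$ are equivalent only when $m=n$.
\end{rem}

\subsection{Application: chiral nets are not spin chains}

\begin{defn}
Let $\cF$ and $\cN$ assign von Neumann algebras to the bounded intervals of $\bbR$, with normal unital inclusions.
An \emph{isomorphism with bounded spread} is a $*$-isomorphism $\alpha\colon\bigcup_I\cF(I)\to\bigcup_I\cN(I)$ for which there is an integer $r\geq1$ with
\[
\alpha(\cF[s,t])\subseteq\cN[s-r,t+r]
\qquad\text{and}\qquad
\alpha^{-1}(\cN[s,t])\subseteq\cF[s-r,t+r]
\]
for all $s<t$.
We require $\alpha^{\pm1}$ to be normal on each local algebra.
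\end{defn}

\begin{defn}\label{defn:chain}
Let $\fX$ be a 3-Hilbert space, and let $(X_k)_{k\in\bbZ}$ be a composable sequence of 1-morphisms in $\fX$.
We assume that the left and right traces of each $\mathrm{id}_{X_k}$ are invertible, which is automatic for nonzero 1-morphisms between simple objects.
Let $(K_k)_{k\in\bbZ}$ be nonzero separable Hilbert spaces.
The associated \emph{fusion spin chain} is
\[
\cF(I):=\End\Big(\bigotimes_{k\in I\cap\bbZ}X_k\Big)\otimes B\Big(\bigotimes_{k\in I\cap\bbZ}K_k\Big).
\]
Ordinary spin chains are the case $\fX=2\Hilb$ and $X_k=\mathrm{id}_{\Hilb}$.
\end{defn}

\begin{lem}\label{lem:transport}
Suppose $\cF$ is isomorphic to a net $\cN$ with spread $r$.
Suppose that for $t\geq2$ there are expectations $E_t\colon\cF[-3r,t]\to\cR_t$, compatible with inclusions, such that each $\cR_t$ has finite dimensional center and $\cF[1,t]\subseteq\cR_t\subseteq\cF[0,t]$.
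Then $\cN$ admits a cut.
\end{lem}
\begin{proof}
Identify the two algebras of local operators.
Let $E$ be the union of the maps $E_t$, and let $\cR$ be the union of the algebras $\cR_t$.
Then $E$ is defined on $\cN[-2r,t]$ for all $t$, and
\[
\bigcup_t\cN[2r,t]\subseteq\cR\subseteq\bigcup_t\cN[-r,t].
\]
Set $M:=\cN[-2r,3r]$.
For $x\in M$, the element $E(x)$ commutes with every $\cN[3r,t]$, because $x$ does and $E$ is an $\cR$--$\cR$ bimodule map.
So $E(x)\in\cN[-r,3r]$ by \eqref{eq:duality}.
Thus $E$ restricts to an expectation of $M$ onto $R:=M\cap\cR$, and
\[
\cN[2r,3r]\subseteq R\subseteq\cN[-r,3r].
\]

As in the proof of Lemma \ref{lem:extend}(2), we have $E(\cN[-2r,t])\subseteq R\vee\cN[3r,t]$ for $t>3r$.
Hence the center of $R$ commutes with all of $\cR$.
Since $R\subseteq\cR_{4r}$, this center lies in the center of $\cR_{4r}$, and so it is finite dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
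(1) Let $\cF$ be a fusion spin chain.
Taking the left partial trace over $X_k$ and dividing by the left trace of $\mathrm{id}_{X_k}$ gives an expectation $\End(X_k\otimes Y)\to\End(Y)$.
It is compatible with tensoring $Y$ on the right.
Apply these maps successively for $k=-3r,\dots,0$, together with faithful normal states on the algebras $B(K_k)$.
We obtain compatible expectations $\cF[-3r,t]\to\cF[1,t]$, whose ranges have finite dimensional centers.
Now apply Lemma \ref{lem:transport} and Theorem \ref{thm:cut}.

(2) The net $\cN\otimes\cB^{\op}$ is isomorphic to $\cF:=\cB\otimes\cB^{\op}$ with some spread $r$.
By Example \ref{ex:identity} and Remark \ref{rem:factor}, $\cF$ admits a cut onto a factor.
After applying a diffeomorphism, we may assume that its interval is $[-3r,2]$, with $a=0$ and $b=1$.
Lemma \ref{lem:extend}, in these coordinates, provides the expectations required by Lemma \ref{lem:transport}.
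So $\cN\otimes\cB^{\op}$ admits a cut, and $c(\cN)=c(\cB)$ by Theorem \ref{thm:cut}.
\end{proof}

\end{document}
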